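\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\tr}{\mathrm{tr}}

\begin{document}
\title{Closed Reeb orbits on spherical space forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We show that a quotient of the standard contact sphere by a free
  linear action admits a Reeb flow with finitely many closed orbits if
  and only if it is a lens space. When the fundamental group is not
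  cyclic, every Reeb flow has infinitely many non-contractible simple
  closed orbits. This holds in all dimensions, with no convexity, index
  or non-degeneracy hypothesis. The proof adapts an observation of Cant,
  Kilgore and Zhang, that the cone of an equivariant continuation map is
  torsion when the group acts freely on the orbits being crossed. On
  long intervals of periods this makes the continuation maps inclusions
  of lattices, and the characters of the quotients give a congruence
  which finitely many orbits cannot satisfy.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma\subset\C^{n}$, $n\ge2$, be a smooth compact hypersurface
which is strictly star-shaped about the origin. Write $\Sigma=\{H=1\}$,
where $H$ is positively homogeneous of degree two, and let $\varphi^{t}$
be the flow of $\dot z=i\nabla H(z)$. On $\Sigma$ this is the Reeb flow,
and its periodic orbits, viewed as subsets, are the \emph{closed
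characteristics}. We study hypersurfaces with symmetries of the
following kind.

\begin{definition}
  A \emph{symmetry} of $\Sigma$ is a unitary or anti-unitary map $h$ of
  $\C^{n}$ with $h(\Sigma)=\Sigma$. Set $\epsilon(h)=1$ in the first
  case and $\epsilon(h)=-1$ in the second, so that
  $h\varphi^{t}=\varphi^{\epsilon(h)t}h$.
\end{definition}

Roughly, we prove that if there are only finitely many closed
characteristics, then each group of symmetries in a certain class must
preserve one of them. A non-cyclic group acting freely cannot do so.

\subsection{Background}

A Reeb flow with finitely many simple closed orbits is called a
\emph{pseudo-rotation}. An irrational ellipsoid is an example, and it
descends to every lens space. It is expected that most closed contact
manifolds admit no pseudo-rotation, and the problem is to decide which
ones do; see the discussion in \cite[\S1.1]{CGG}.

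In dimension three the problem is essentially solved. By work of
Cristofaro-Gardiner, Hryniewicz, Hutchings and Liu \cite{CGHHL1,CGHHL2},
a closed connected contact three-manifold with torsion first Chern class
which admits a pseudo-rotation is a lens space (we count the sphere as a
lens space). For non-degenerate flows the hypothesis on the Chern class
is not needed \cite{CDR}. The tools used there are three-dimensional.

In higher dimensions, the criteria known to us which exclude
pseudo-rotations on a given contact manifold are of two types. The first
goes back to Gromoll and Meyer \cite{GM2} and requires unbounded Betti
numbers \cite{McL,HM}. The second is modelled on the Conley conjecture
and uses infinitely many free homotopy classes or symplectically
degenerate maxima \cite{GGM,GS,FP}. Neither applies to a \emph{spherical
space form}:
\[
  Y=S^{2n-1}/\Gamma,\qquad\Gamma\subset\mathrm{U}(n)
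  \text{ finite and acting freely},
\]
with its standard contact structure. Indeed, $Y$ has a finite
fundamental group and carries a periodic Reeb flow, just as a lens space
does.

The closest earlier result is due to \c{C}ineli, Ginzburg and G\"urel.
They show that on a \emph{dynamically convex} hypersurface with finitely
many closed characteristics, the homologically visible orbits have
distinct periods \cite[Corollary~D]{CGG}. Such an orbit is preserved by
all unitary symmetries, so their work excludes dynamically convex
pseudo-rotations on $Y$ when $\Gamma$ is not cyclic. For finite lower
bounds on lens spaces under convexity hypotheses, see \cite{ALM}. A
symmetry, namely reversibility, is also what forces infinitely many
orbits in the recent solutions of the closed geodesic problem on spheres
\cite{OAI} and on rank one symmetric spaces \cite{CDZ}; we do not use
those results.

\subsection{Statement of main results and examples}

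Our first theorem settles the problem for all spherical space forms.

\begin{theorem}\label{thm:main}
  Let $Y=S^{2n-1}/\Gamma$ be a spherical space form with $n\ge2$, and
  let $\alpha$ be any contact form for its standard contact structure.
  \begin{enumerate}[label=(\arabic*)]
  \item\label{main-1} If $\gamma\in\Gamma=\pi_{1}(Y)$ has a non-cyclic
    centralizer, then infinitely many simple closed Reeb orbits of
    $\alpha$ have an iterate in the free homotopy class of $\gamma$.
  \item\label{main-2} If $\Gamma$ is not cyclic, then $\alpha$ has
    infinitely many non-contractible simple closed Reeb orbits.
  \end{enumerate}
  Consequently, $Y$ admits a pseudo-rotation if and only if $\Gamma$ is
  cyclic.
\end{theorem}

For $n=2$ the last sentence is contained in \cite{CGHHL1,CGHHL2}. As far
as we know, the statements about homotopy classes are new in that
dimension too. Theorem \ref{thm:main} is deduced from a fixed point
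theorem in which the group need not act freely.

\begin{theorem}\label{thm:fixed}
  Let $\Gamma$ be a finite group of symmetries of $\Sigma$, and let
  $\gamma$ be a unitary symmetry of finite order $d\ge1$. Suppose that:
  \begin{enumerate}[label=(H\arabic*)]
  \item\label{H1} $\Gamma$ has a normal subgroup $L$ of unitary maps,
    whose index is a power of a prime $r$, and which is either trivial
    or of prime order $\ell\nmid d$;
  \item\label{H2} $\langle\gamma\rangle$ acts freely on $\Sigma$, and
    $h\gamma h^{-1}=\gamma^{\epsilon(h)}$ for all $h\in\Gamma$.
  \end{enumerate}
  If only finitely many closed characteristics are invariant under
  $\gamma$, then one of them is invariant under $\Gamma$.
\end{theorem}

The choice $\gamma=1$ always satisfies \ref{H2}. Here are some examples.

\subsubsection{Space forms}
Theorem \ref{thm:main} applies to $S^{4m-1}/\Gamma$, where
$\Gamma\subset\mathrm{SU}(2)$ is a binary dihedral or binary polyhedral
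group acting diagonally on $(\C^{2})^{m}$. In dimension five it applies
to the quotient of $S^{5}$ by the group
$\langle a,b\mid a^{7}=b^{9}=1,\ bab^{-1}=a^{2}\rangle$; see
\cite{Wolf}.

\subsubsection{Quaternionic time reversal}
Suppose that $\Sigma$ has an anti-unitary symmetry $j$ with $j^{2}=-1$.
If $j$ preserved a closed characteristic, it would reverse its
orientation and so fix a point, which is impossible. Theorem
\ref{thm:fixed}, with $\Gamma=\langle j\rangle$, $L=1$ and $\gamma=-1$,
shows that $\Sigma$ carries infinitely many centrally symmetric closed
characteristics.

\subsubsection{Dihedral symmetry}
Unitary symmetries which preserve a closed characteristic act on it by
time translation, so their commutators fix it pointwise. Hence if
$\Gamma\subset\mathrm{U}(n)$ satisfies \ref{H1} and $[\Gamma,\Gamma]$
fixes no non-zero vector, then every $\Gamma$-invariant $\Sigma$ has
infinitely many closed characteristics. This covers the star-shaped
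energy levels of any system of $m$ particles in the plane which is
invariant under the symmetry group of an equilateral triangle, as the
H\'enon--Heiles system is for $m=1$.

\subsection{The structural theorem}\label{sec:structure}

From now on we assume \ref{H1} and \ref{H2}, and that the set $\CC$ of
$\gamma$-invariant closed characteristics is finite. For $t>0$ put:
\[
  \CC_{t}=\{c\in\CC:\varphi^{t}=\gamma\text{ on }c\},\qquad
  \Spec=\{t>0:\CC_{t}\ne\emptyset\}.
\]
Every solution $z\in\Sigma$ of $\varphi^{t}z=\gamma z$ lies on an element
of $\CC_{t}$. The group $\Gamma$ permutes $\CC_{t}$, by \ref{H2}. Each
$c\in\CC$ contributes to $\Spec$ an arithmetic progression whose step is
the minimal period $T_{c}$ of $c$.

Cohomology has coefficients in $\kk=\Z/p\Z$, where $p$ is an odd prime
such that:
\begin{equation}\label{eq:p}
  p\equiv1\bmod d,\quad\text{and }p\text{ is a primitive root modulo }
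  \ell\text{ if }L\ne1.
\end{equation}
There are infinitely many such primes by Dirichlet's theorem. The first
condition gives $p\,\Spec\subset\Spec$. By the second, if $L\ne 1$, a
finite-dimensional $\kk[L]$-module $M$ is a sum of $a$ trivial modules
and $b$ copies of a single irreducible module of dimension $\ell-1$. We
set $\tr(M)=a-b\in\Z$. This number is additive in exact sequences,
vanishes on free modules, and is unchanged if the action is twisted by
an automorphism of $L$. If $L=1$ we set $\tr=\dim$. For a graded module
we write:
\[
  \dim_{q}M=\sum_{m}\dim(M^{m})q^{m},\qquad
  \tr_{q}M=\sum_{m}\tr(M^{m})q^{m}.
\]

In \S\ref{sec:model} we construct a constant $\tau_{0}>0$ and, for each
even $K$, a representation $W_{K}$ of $\Gamma$ with an increasing family
of invariant open cones $U_{t}\subset W_{K}$, $0<t\le K\tau_{0}$. Define:
\[
  V_{t}^{m}=H^{m+nK}(W_{K},U_{t}),\qquad t\notin\Spec.
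\]
These groups play the role of filtered symplectic cohomology in the
class $\gamma$. The restriction maps $V_{t'}\to V_{t}$, $t<t'$, are the
\emph{continuation maps}. A \emph{crossing} is a triple $t_{-}<t<t_{+}$
with $[t_{-},t_{+}]\cap\Spec=\{t\}$.

\begin{theorem}\label{thm:structure}
  There are real numbers $\rho_{c}$, $c\in\CC$, and positive integers  $B,C,D$, all independent of $p$, such that the following hold.
  \begin{enumerate}[label=(\alph*)]
  \item\label{S-a} The polynomial $\dim_{q}V_{t}$ is independent of $K$.
    The continuation map is an isomorphism if $[t,t']$ misses $\Spec$,
    and $\dim V_{t}=1$ for small $t$.
  \item\label{S-b} At a crossing,
    $H^{*+nK}(U_{t_{+}},U_{t_{-}})=\bigoplus_{c\in\CC_{t}}\Loc(c,t)$,
    and $\Gamma$ permutes the summands. The space $\Loc(c,t)$ is
    supported in degrees $m$ with $|m-\rho_{c}t|\le C-1$, and its graded
    dimension is independent of $K$.
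  \item\label{S-c} We have $\dim V_{t}\le D$. If $V_{t}^{m}\ne0$, then
    $\Loc^{m}(c,s)\ne0$ for some $s\in[t,t+B+1]$ and $c\in\CC_{s}$, and
    $|m-\rho_{c}t|\le C$ for this $c$.
  \item\label{S-d} If $t\notin\Spec$, then $\dim V_{t}\ge\dim V_{t/p}$.
  \item\label{S-e} Consider a crossing with $t\notin p\,\Spec$ and
    $\dim V_{t_{\pm}}=\dim V_{t_{\pm}/p}$, and let $2p$ divide $K$. There
    are graded spaces $\Loc_{\eq}(c,t)$, permuted by $\Gamma$, such
    that:
    \begin{equation}\label{eq:crossing}
      \tr_{q}V_{t_{+}}-\tr_{q}V_{t_{-}}
      =(q-1)\,\tr_{q}\bigoplus_{c\in\CC_{t}}\Loc_{\eq}(c,t),
    \end{equation}
    and the same holds with $\dim_{q}$ in place of $\tr_{q}$. The space
    $\Loc_{\eq}(c,t)$ is supported in degrees $m$ with
    $|m-\rho_{c}t|\le C-1$, and it vanishes only if $\Loc(c,t)$ does.
  \end{enumerate}
\end{theorem}

\subsection{Torsion cones}

Part \ref{S-e} is where we use the idea of Cant, Kilgore and Zhang
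\cite{CKZ}. They consider a finite group acting on a filling, freely at
infinity. They show that the cone of a continuation map is assembled
from local contributions on which the group acts freely. The cone is
therefore torsion over $\kk[[x]]$, and free parts are carried injectively
by continuation.

We apply this to a different group, namely $\Z/p\Z$ rotating loops, which
acts freely on the orbits at all crossings outside the sparse set
$p\,\Spec$. When Smith's inequality \ref{S-d} is an equality, the
equivariant modules have no torsion. A continuation map is then an
inclusion of lattices whose quotient is the whole local contribution,
and \eqref{eq:crossing} records the character of this quotient. If no
orbit is $\Gamma$-invariant, then $\tr_{q}V_{t}$ stays constant modulo
$r$ on long intervals while the degrees of $V_{t}$ drift. It must
therefore vanish modulo $r$, although its value at $q=-1$ is $\pm1$
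modulo $r$.

The use of Smith's inequality together with a uniform vanishing of
continuation maps comes from \cite{She} and, for Reeb flows, from
\cite{CGG}; the vanishing is the analogue of a result in \cite{GS}. We
work with generating functions in the manner of \cite{Giv,The,All}, so
that only finite-dimensional topology is needed.

\section{A finite-dimensional model for continuation maps}
\label{sec:model}

Write $\langle\cdot,\cdot\rangle$ for the real inner product and
$\omega(u,v)=\langle iu,v\rangle$.

\subsection{The discrete action}

Choose $\tau_{0}>0$ with $\|d\varphi^{s}-1\|\le1/2$ on $\C^{n}\setminus0$
for $0\le s\le\tau_{0}$. Then $z\mapsto w=\frac12(z+\varphi^{s}z)$ is a
homeomorphism of $\C^{n}$, and a diffeomorphism away from $0$. The
function $f_{s}(w)=\frac12\omega(z,\varphi^{s}z)$ is the usual midpoint
generating function of $\varphi^{s}$, and satisfies:
\begin{equation}\label{eq:gf}
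  \varphi^{s}z-z=i\nabla f_{s}(w),\qquad
  \partial_{s}f_{s}(w)=H(z),\qquad f_{0}=0.
\end{equation}
(Both identities follow by differentiating the definition, using that
$d\varphi^{s}$ is symplectic and sends $z$ to $\varphi^{s}z$.) It is
homogeneous of degree two in $w$, of class $C^{1}$ in $(s,w)$, smooth
where $w\ne0$, and invariant under all symmetries. By \eqref{eq:gf}
there is $\kappa>0$ with:
\begin{equation}\label{eq:kappa}
  \partial_{s}f_{s}(w)\ge\kappa|w|^{2}.
\end{equation}

For even $K$, let $E_{K}$ be the space of sequences $v:\Z\to\C^{n}$ with
$v_{j+K}=\gamma v_{j}$. The \emph{midpoints} of $v$ are
$w_{j}=\frac12(v_{j}+v_{j+1})$. Let $N_{K}\subset E_{K}$ be the subspace
where all midpoints vanish; it consists of the sequences $(-1)^{j}a$ with
$\gamma a=a$. Put $W_{K}=E_{K}/N_{K}$. We write $W_{K}(\gamma)$ when the
twist needs to be specified.

Let $Q(v)=\frac12\sum_{j=1}^{K}\omega(v_{j},v_{j+1})$. Summation by parts
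gives:
\begin{equation}\label{eq:polar}
  Q(v+y)=Q(v)+Q(y)+\sum_{j=1}^{K}\omega(w_{j},y_{j+1}-y_{j}),
\end{equation}
where $w_{j}$ are the midpoints of $v$. In particular $Q$ descends to
$W_{K}$. For a vector of steps $\mathbf{s}\in[0,\tau_{0}]^{K}$ define:
\[
  A_{\mathbf{s}}:W_{K}\to\R,\qquad
  A_{\mathbf{s}}(v)=Q(v)-\sum_{j=1}^{K}f_{s_{j}}(w_{j}).
\]
When all steps equal $t/K$ we write $A_{t}$, and we set
$U_{t}=\{A_{t}<0\}$. By \eqref{eq:kappa}, $\partial_{t}A_{t}<0$ on
$W_{K}\setminus0$.

\begin{lemma}\label{lem:crit}
  Let $t=\sum s_{j}$. The critical points of $A_{\mathbf{s}}$ correspond
  bijectively to the solutions $z\in\C^{n}$ of $\varphi^{t}z=\gamma z$.
  For $z\ne0$, the function $A_{\mathbf s}$ is smooth near the critical
  point, and the kernel of its Hessian is isomorphic to
  $\ker(\gamma^{-1}d\varphi^{t}(z)-1)$.
\end{lemma}
\begin{proof}
  Extend $\mathbf{s}$ periodically and put
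  $e_{j}=v_{j+1}-v_{j}-i\nabla f_{s_{j}}(w_{j})$, so that $e\in E_{K}$.
  The gradient of $A_{\mathbf{s}}$ with respect to $v_{j}$ is
  $(e_{j}+e_{j-1})/2i$. Thus $v$ is critical if and only if
  $e\in N_{K}$. In that case $v+e/2$ is the unique representative of the
  class of $v$ with $e=0$. By \eqref{eq:gf}, the equation $e=0$ says that
  $v_{j+1}=\varphi^{s_{j}}v_{j}$ for all $j$. If $v_{1}\ne0$, then all
  midpoints are non-zero, which gives smoothness. The same computation
  applied to the linearized equations identifies the kernel.
\end{proof}

\subsection{Symmetries}\label{sec:sym}

The group $\Gamma$ acts on $W_{K}$ by
$(h\cdot v)_{j}=hv_{\epsilon(h)j}$. This is well-defined by \ref{H2},
and it preserves $A_{t}$.

Suppose that $\gamma=\delta^{m}$ with $\delta\in\langle\gamma\rangle$,
and that $K=mK'$ with $K'$ even. The map
$(\theta v)_{j}=\delta^{-1}v_{j+K'}$ generates an action of $\Z/m\Z$ on
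$W_{K}(\gamma)$ which preserves $A_{t}$. Its fixed subspace is
$W_{K'}(\delta)$, and:
\begin{equation}\label{eq:fixed}
  A_{t}|_{W_{K'}(\delta)}=mA_{t/m}.
\end{equation}
By \eqref{eq:p} we may take $m=p$ and $\delta=\gamma$. In that case
$h\theta h^{-1}=\theta^{\epsilon(h)}$ for $h\in\Gamma$.

\subsection{Invariance}

We use the following standard principle. Let $F_{\lambda}$,
$\lambda\in[0,1]$, be a $C^{1}$-continuous family of functions on a
vector space, homogeneous of degree two and without non-zero critical
points. By Euler's identity, $0$ is a regular value of each
$F_{\lambda}$ on the unit sphere. A pseudo-gradient flow then shows that
the inclusion of each $\{F_{\lambda}<0\}$ into
$\{(\lambda,v):F_{\lambda}(v)<0\}$ is a homotopy equivalence. This holds
equivariantly for a finite linear group preserving the family. If
$F_{\lambda}\ge F'_{\lambda}$ are two such families, it follows that the
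map induced on cohomology by $\{F_{\lambda}<0\}\subset\{F'_{\lambda}<0\}$
is independent of $\lambda$, up to isomorphism.

\begin{proof}[Proof of Theorem \ref{thm:structure}\ref{S-a}]
  The statement about continuation maps follows from this principle and
  Lemma \ref{lem:crit}.

  To compare $K$ with $K+2$, first move the steps linearly from
  $(\frac{t}{K+2},\dots,\frac{t}{K+2})$ to
  $(\frac tK,\dots,\frac tK,0,0)$, keeping their sum fixed. On $E_{K+2}$
  use the coordinates:
  \[
    v=(v_{1},\dots,v_{K})\in E_{K},\qquad b=v_{K+1}-\gamma v_{1},\qquad
    u=v_{K+2}.
  \]
  Restricting $v$ to a complement of $N_{K}$ gives a complement of
  $N_{K+2}$. There the action has the form
  $F_{t}(v,b)+\frac12\omega(b,u)$, with $F_{t}(v,0)=A_{t}(v)$. Now deform
  it through:
  \begin{equation}\label{eq:stab}
    F_{t}(v,\lambda b)+\tfrac12\omega(b,u),\qquad\lambda\in[0,1].
  \end{equation}
  For every $\lambda$, a critical point of \eqref{eq:stab} has $b=0$,
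  has $v$ critical for $A_{t}$, and has $u$ determined by $v$, with
  $u=0$ if $v=0$. So there are no non-zero critical points when
  $t\notin\Spec$. At $\lambda=0$ we obtain the direct sum of $A_{t}$ and
  a non-degenerate quadratic form of index $2n$. This shifts cohomology
  by $2n$, as required.

  Finally, deform $H$ linearly to $|z|^{2}$. For all small $t>0$ the
  equation $\varphi^{t}z=\gamma z$ has no non-zero solution anywhere
  along the deformation: if $\gamma=1$ this is because the vector fields
  do not vanish on the unit sphere, and otherwise because $\gamma$ has no
  fixed point there. For $H=|z|^{2}$ the function $A_{t}$ is a
  non-degenerate quadratic form, so $\dim V_{t}=1$.
\end{proof}

\subsection{Vanishing of long continuation maps}

Fix an integer $B\ge\pi^{2}/\kappa$.

\begin{lemma}\label{lem:vanish}
  Let $t,t'\notin\Spec$ with $t'\ge t+B$. For large $K$, the
  continuation map $V_{t'}\to V_{t}$ is zero.
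\end{lemma}
\begin{proof}
  Choose $M\ge4$ with $(t'-t)/M\le\tau_{0}$, and then $K>M$ with
  $t/(K-M)\le\tau_{0}$. Consider two step vectors whose last $K-M$
  entries equal $t/(K-M)$, and whose first $M$ entries equal $0$ and
  $(t'-t)/M$ respectively. Call the actions $A\ge A'$. Linear
  interpolation of steps joins the pair $(A,A')$ to $(A_{t},A_{t'})$,
  preserving the inequality and the two sums. So it suffices to show
  that $\{A'<0\}$ is non-empty and that $\{A<0\}$ is contractible inside
  it.

  Fix a unit vector $a\in\C^{n}$. Define $y\in E_{K}$ by
  $y_{j}=(e^{2\pi i(j-1)/M}-1)a$ for $1\le j\le M$, and $y_{j}=0$ for
  $M<j\le K$. This traces a regular $M$-gon, so:
  \[
    Q(y)=\tfrac M2\sin\tfrac{2\pi}{M}\ge2,\qquad
    \sum_{j}|y_{j+1}-y_{j}|^{2}\le\frac{4\pi^{2}}{M}.
  \]
  Let $\beta(v)=\sum_{j=1}^{M}\omega(w_{j},y_{j+1}-y_{j})$. By
  \eqref{eq:polar} we have $\beta(y)=2Q(y)\ne0$, so each element of
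  $W_{K}$ is uniquely $v+sy$ with $\beta(v)=0$ and $s\in\R$. The
  midpoints of $y$ vanish for $M<j\le K$, and the other midpoints enter
  $A$ only through $Q$. Hence:
  \[
    A(v+sy)=A(v)+s^{2}Q(y).
  \]
  On the other hand, \eqref{eq:kappa} and the Cauchy--Schwarz inequality
  give:
  \[
    A-A'\ge\frac{\kappa B}{M}\sum_{j=1}^{M}|w_{j}|^{2}
    \ge\frac{\kappa B}{4\pi^{2}}\,\beta^{2}\ge\frac{\beta^{2}}{4}.
  \]
  Therefore
  $A'(v+sy)\le A(v)+s^{2}(Q(y)-Q(y)^{2})\le A(v)-s^{2}Q(y)$. In
  particular $A'(y)<0$. To contract $\{A<0\}$, first shrink $s$ to $0$,
  which stays in $\{A<0\}$. Then follow the segment from $v$ to $y$,
  which stays in $\{A'<0\}$.
\end{proof}

\section{Local cohomology of a crossing}\label{sec:local}

\subsection{Splitting the cone}\label{sec:split}

Fix a crossing $t_{-}<t<t_{+}$, and identify the set of rays in $W_{K}$
with the unit sphere of an invariant inner product. On the compact
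subset $\{A_{t_{+}}\le0\le A_{t_{-}}\}$ of the sphere, the equation
$A_{\tau(v)}(v)=0$ defines a $C^{1}$ function $\tau$ with values in
$[t_{-},t_{+}]$. By Euler's identity, $v$ is critical for $\tau$ if and
only if it is critical for $A_{\tau(v)}$. Lemma \ref{lem:crit} shows that
the critical set of $\tau$ is a disjoint union of circles $Z_{c}$,
$c\in\CC_{t}$, all at level $t$, and that $\tau$ is smooth near them.

Along $Z_{c}$, the Hessian of $\tau$ is a positive multiple of the
Hessian of $A_{t}$ restricted to the sphere. The radial direction lies in
the kernel of the latter. So the two Hessians have the same index, and
the nullity of $\tau$ is constant along $Z_{c}$ and less than $2n$.

Each $Z_{c}$ is an isolated invariant set of a negative pseudo-gradient
flow of $\tau$, and no flow line joins two of them. Thus the pair
$(U_{t_{+}},U_{t_{-}})$ represents the wedge of their Conley indices,
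equivariantly for any finite group of the symmetries in \S\ref{sec:sym};
see \cite{Con,Flo}. Define $\Loc^{m}(c,t)$ to be the cohomology of the
index of $Z_{c}$ in degree $m+nK$. This gives the splitting in Theorem
\ref{thm:structure}\ref{S-b}.

We recall the standard properties of the local cohomology of an isolated
critical circle $Z$ of a smooth function $\tau$, with constant nullity
along $Z$; see \cite{Con,GM1,GM2}.
\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} \emph{(finiteness)} With coefficients in $\Z$, or in a
  rank one local system of $\Z$-modules near $Z$, it is finitely
  generated.
\item\label{L2} \emph{(continuation)} It is unchanged under deformations
  in which $Z$ stays uniformly isolated.
\item\label{L3} \emph{(shifting)} Let $X\supset Z$ be a submanifold to
  which $\nabla\tau$ is tangent, and whose tangent spaces along $Z$
  contain the kernel of the Hessian. Then the local cohomology of $\tau$
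  is that of $\tau|_{X}$, with coefficients twisted by the orientation
  line of the negative normal bundle, and shifted by the rank of this
  bundle.
\item\label{L4} \emph{(support)} It lies in degrees between the index
  and the index plus the nullity.
\end{enumerate}
The last two are consequences of the Morse lemma with parameters and the
Thom isomorphism.

\begin{lemma}\label{lem:loc-K}
  The graded space $\Loc(c,t)$ is independent of $K$, up to isomorphism.
\end{lemma}
\begin{proof}
  Use the two deformations from the proof of Theorem
  \ref{thm:structure}\ref{S-a}, with all steps proportional to $t$.
  Throughout, the $t$-derivative is negative near the critical circle,
  so $\tau$ is defined and smooth there. Its critical points are given
  by the solutions of $\varphi^{s}z=\gamma z$, so the circle stays
  uniformly isolated and \ref{L2} applies. At the end, \ref{L3} applies
  to $X=\{b=u=0\}$, whose negative normal bundle is trivial of rank
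  $2n$.
\end{proof}

\subsection{Iterates}

The next statement is a version of the lemmas of Gromoll and Meyer
\cite{GM2}.

\begin{proposition}\label{prop:GM}
  For each $c\in\CC$ there are $\rho_{c}\in\R$ and $D_{c}\in\Z$,
  independent of $p$, such that whenever $c\in\CC_{t}$, the space
  $\Loc(c,t)$ has dimension at most $D_{c}$ and is supported in degrees
  $m$ with $|m-\rho_{c}t|\le4n$.
\end{proposition}
\begin{proof}
  Put $T=T_{c}/d$ and fix $z\in c$. Since $\langle\gamma\rangle$ acts
  freely on $c$ by time translations, there is a unique
  $\delta\in\langle\gamma\rangle$ with $\varphi^{T}=\delta$ on $c$. We
  have $c\in\CC_{t}$ exactly when $t=kT$ with $\delta^{k}=\gamma$. Fix
  an even $K_{1}>T/\tau_{0}$. By Lemma \ref{lem:loc-K} we may compute
  $\Loc(c,kT)$ with $K=kK_{1}$.

  \emph{Degrees.} The Hessian at the critical point given by $z$ is a
  sum $\sum_{j=1}^{K}b_{j}(y_{j},y_{j+1})$ of quadratic forms. These do
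  not depend on $k$, and
  $b_{j+K_{1}}(\delta y,\delta y')=b_{j}(y,y')$. For any $k\ge1$, let
  $\iota_{k}$ be the index of $\sum_{j=1}^{kK_{1}}b_{j}$ on sequences
  with $y_{1}=y_{kK_{1}+1}=0$. Setting one intermediate variable to zero
  is a condition of codimension $2n$ which decouples the form, so:
  \[
    \iota_{k}+\iota_{l}\le\iota_{k+l}\le\iota_{k}+\iota_{l}+2n.
  \]
  Hence $\bar\iota=\lim\iota_{k}/k$ exists, and
  $\iota_{k}\le k\bar\iota\le\iota_{k}+2n$. The index of $Z_{c}$ also
  lies between $\iota_{k}$ and $\iota_{k}+2n$. By \ref{L4}, the claim
  about degrees holds with $\rho_{c}=(\bar\iota-nK_{1})/T$.

  \emph{Dimensions.} Let $P=\delta^{-1}d\varphi^{T}(z)$, so that
  $\gamma^{-1}d\varphi^{kT}(z)=P^{k}$. Let $N$ be a common multiple of
  the orders of the roots of unity among the eigenvalues of $P$, and put
  $k_{0}=\gcd(k,N)$. Then $\ker(P^{k}-1)=\ker(P^{k_{0}}-1)$. Apply
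  \S\ref{sec:sym} with $m=k/k_{0}$ and $\gamma=(\delta^{k_{0}})^{m}$, and
  let $X$ be the unit sphere of the fixed subspace
  $W_{k_{0}K_{1}}(\delta^{k_{0}})$. It contains $Z_{c}$, and
  $\nabla\tau$ is tangent to it. By Lemma \ref{lem:crit}, applied in
  both spaces, it also contains the kernel of the Hessian. By
  \eqref{eq:fixed}, the function $\tau|_{X}/m$ depends only on $c$ and
  $k_{0}$. There are finitely many values of $k_{0}$, and two rank one
  local systems of $\Z$-modules near a circle. So \ref{L3}, \ref{L1} and
  the universal coefficient theorem bound the dimension independently of
  $k$ and $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}\ref{S-b} and \ref{S-c}]
  Choose an integer $C\ge4n+1+(B+1)\max|\rho_{c}|$. Part \ref{S-b} is
  now proved. For \ref{S-c}, choose $t'\in[t+B,t+B+1]$ outside $\Spec$
  and take $K$ large. By Lemma \ref{lem:vanish} and the exact sequence of
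  a triple, $V_{t}^{m}$ injects into $H^{m+nK}(U_{t'},U_{t})$. Therefore:
  \[
    \dim V_{t}^{m}\le\sum_{t<s<t'}\ \sum_{c\in\CC_{s}}\dim\Loc^{m}(c,s).
  \]
  The number of terms is bounded independently of $t$, so Proposition
  \ref{prop:GM} gives all the claims.
\end{proof}

\section{Localization and inclusions of lattices}\label{sec:smith}

\subsection{Reminder on Smith theory}

Let $G=\Z/p\Z$. Then $H^{*}(BG)$ is the tensor product of $\kk[x]$, with
$x$ of degree two, and an exterior algebra on a class of degree one. Its
Poincar\'e series is $1/(1-q)$. For a finite $G$-CW pair $X$, we need the
following facts about the Borel cohomology $H_{G}^{*}(X)$; see
\cite[Chapter~VII]{Bre}.
\begin{enumerate}[label=(S\arabic*)]
\item\label{Sm1} If $H^{*}(X^{G})=0$, then $H_{G}^{*}(X)$ is
  $x$-torsion.
\item\label{Sm2} We have $\dim H^{*}(X)\ge\dim H^{*}(X^{G})$. If equality
  holds, then $H_{G}^{*}(X)\to H^{*}(X)$ is onto, and
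  $H_{G}^{*}(X)\cong H^{*}(X)\otimes H^{*}(BG)$ as
  $H^{*}(BG)$-modules.
\item\label{Sm3} Suppose $H^{*}(X)\ne0$, with lowest degree $a$ and
  highest degree $b$. Then $H_{G}^{m}(X)=0$ for $m<a$, and
  $H_{G}^{a}(X)=H^{a}(X)^{G}\ne0$. Multiplication by $x$ is bijective on
  degrees $m>b$. If $H^{*}(X)=0$, then $H^{*}_{G}(X)=0$.
\end{enumerate}
If a group of order prime to $p$ acts on $X$ and commutes with $G$, then
the isomorphism in \ref{Sm2} can be chosen equivariant, by averaging a
section of $H_{G}^{*}(X)\to H^{*}(X)$.

\subsection{The crossing formula}

Let $2p$ divide $K$, and let $G$ act on $W_{K}$ as in \S\ref{sec:sym}.
For $t\notin\Spec$, the pair $(W_{K},U_{t})$ has the equivariant homotopy
type of a finite $G$-CW pair, since $0$ is a regular value of $A_{t}$ on
the sphere. By \eqref{eq:fixed}, its fixed set is $(W_{K/p},U_{t/p})$.
Note that $t/p\notin\Spec$, because $p\,\Spec\subset\Spec$. So Theorem
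\ref{thm:structure}\ref{S-d} follows from \ref{Sm2} and part \ref{S-a}.

\begin{proof}[Proof of Theorem \ref{thm:structure}\ref{S-e}]
  Put $M_{\pm}=H_{G}^{*+nK}(W_{K},U_{t_{\pm}})$. By hypothesis and
  \ref{Sm2}, these are free $\kk[x]$-modules, and:
  \begin{equation}\label{eq:free}
    \tr_{q}M_{\pm}=\frac{\tr_{q}V_{t_{\pm}}}{1-q}.
  \end{equation}
  Here we use that $L$ commutes with $G$.

  The group $G$ preserves each circle $Z_{c}$. Let $\Loc_{\eq}^{m}(c,t)$
  be the Borel cohomology of its Conley index in degree $m+nK$. By
  \S\ref{sec:split}, the cone of the equivariant continuation map has
  cohomology:
  \[
    \mathcal{K}=H_{G}^{*+nK}(U_{t_{+}},U_{t_{-}})
    =\bigoplus_{c\in\CC_{t}}\Loc_{\eq}(c,t).
  \]
  The summands are permuted by $\Gamma$, which normalizes $G$.

  Since $t\notin p\,\Spec$ and $p\,\Spec\subset\Spec$, the interval
  $[t_{-}/p,t_{+}/p]$ misses $\Spec$. Thus the fixed set of the pair
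  $(U_{t_{+}},U_{t_{-}})$ is acyclic, and $\mathcal{K}$ is $x$-torsion by
  \ref{Sm1}. The connecting map from $\mathcal{K}$ to the free module
  $M_{+}$ must vanish. We obtain a short exact sequence of graded
  $L$-modules:
  \[
    0\longrightarrow M_{+}\longrightarrow M_{-}\longrightarrow
    \mathcal{K}\longrightarrow0.
  \]
  Together with \eqref{eq:free} this is \eqref{eq:crossing}, and the
  argument for $\dim_{q}$ is identical.

  Finally, each $\Loc_{\eq}(c,t)$ is $x$-torsion. By \ref{Sm3} it
  vanishes in degrees above and below those of $\Loc(c,t)$, and it is
  non-zero if $\Loc(c,t)$ is.
\end{proof}

\section{Proofs of the main results}

\subsection{Proof of Theorem \ref{thm:fixed}}

The set $\CC$ is non-empty, by parts \ref{S-a} and \ref{S-c} of Theorem
\ref{thm:structure}. Suppose, for a contradiction, that no element of
$\CC$ is $\Gamma$-invariant.

\subsubsection{Divisibility}\label{sec:div}

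We claim that for every $m$ and $t\in\Spec$:
\begin{equation}\label{eq:div}
  \tr\bigoplus_{c\in\CC_{t}}\Loc^{m}(c,t)\equiv0\mod r,
\end{equation}
and that the same holds for $\Loc_{\eq}$ whenever it is defined. The
elements of $\CC_{t}$ which are not $L$-invariant are permuted freely by
$L$. Their summands form a free module, of trace zero. The $r$-group
$\Gamma/L$ acts without fixed points on the remaining elements, so its
orbits have sizes divisible by $r$. Two summands in the same orbit are
isomorphic up to an automorphism of $L$, and so have equal traces. This
proves the claim.

For small $t$ the module $V_{t}$ is one-dimensional, so its trace is
$\pm1$. The exact sequences of the crossings and \eqref{eq:div} then
give, for every $K$ and every $t\notin\Spec$ with $t\le K\tau_{0}$:
\begin{equation}\label{eq:lef}
  (\tr_{q}V_{t})|_{q=-1}\equiv\pm1\mod r.
\end{equation}

\subsubsection{A long interval on which Smith's inequality is sharp}

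Choose $\Lambda\ge B+1$ such that $|\rho_{c}|\Lambda>2C$ whenever
$\rho_{c}\ne0$. Let $T_{0}=\min T_{c}$. Choose a prime $p$ satisfying
\eqref{eq:p} and so large that:
\[
  \Lambda':=\frac{pT_{0}}{2|\CC|+1}\ge(2CD+1)(\Lambda+2).
\]
This is possible because $B,C,D$ and $\rho_{c}$ do not depend on $p$.

By \ref{S-c}, the function $\dim V_{t}$ attains a maximum $D_{p}$. By
\ref{S-a}, it equals $D_{p}$ on some interval $(a,b)$ disjoint from
$\Spec$. Let $j\ge1$, and let $t\in(p^{j}a,p^{j}b)$ lie outside $\Spec$.
Repeated use of \ref{S-d} gives:
\[
  D_{p}\ge\dim V_{t}\ge\dim V_{t/p}\ge\dots\ge\dim V_{t/p^{j}}=D_{p}.
\]
Thus $\dim V_{t}=\dim V_{t/p}$.

Take $j$ large, so that $(p^{j}a,p^{j}b)$ contains a closed interval of
length $pT_{0}$. Such an interval meets $p\,\Spec$ in at most $2|\CC|$
points. So it contains an open interval $J$ of length $\Lambda'$ which is
disjoint from $p\,\Spec$. Fix a multiple $K$ of $2p$ with
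$K\tau_{0}>p^{j}b$. Part \ref{S-e} now applies to every crossing in $J$.

For $\rho\in\{0\}\cup\{\rho_{c}:c\in\CC\}$, define the set of degrees:
\[
  I_{\rho}=\{m\in\Z:|m-\rho s|\le C\text{ for some }s\in J\}.
\]
The length of $J$ does not depend on $j$, while $\inf J\to\infty$ with
$j$. We may therefore assume that the sets $I_{\rho}$ are pairwise
disjoint.

\subsubsection{Orbits with $\rho_{c}=0$}

For $t\in J\setminus\Spec$ put
$\sigma(t)=\sum_{m\in I_{0}}m\dim V_{t}^{m}$, so that
$|\sigma(t)|\le CD$. At a crossing $t$ in $J$, the contribution of $c$ to
the right side of \eqref{eq:crossing} is supported in $I_{\rho_{c}}$.
Restrict the $\dim_{q}$ version of \eqref{eq:crossing} to the degrees in
$I_{0}$, and differentiate at $q=1$. This gives:
\[
  \sigma(t_{+})-\sigma(t_{-})
  =\sum_{c\in\CC_{t},\ \rho_{c}=0}\dim\Loc_{\eq}(c,t)\ge0.
\]
Hence the right side is non-zero for at most $2CD$ values of $t\in J$.
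Removing these, we find an open interval $J'\subset J$ of length
$\Lambda+2$ such that:
\begin{equation}\label{eq:invisible}
  \Loc(c,s)=0\quad\text{whenever }s\in J',\ c\in\CC_{s}\text{ and }
  \rho_{c}=0.
\end{equation}

\subsubsection{Conclusion}

Choose $t,t'\in J'\setminus\Spec$ with $t'-t\ge\Lambda$. Then
$[t,t+B+1]\subset J'$. By \ref{S-c} and \eqref{eq:invisible}, every
degree $m$ of $V_{t}$ satisfies $|m-\rho t|\le C$ for some
$\rho=\rho_{c}\ne0$. Every degree $m'$ of $V_{t'}$ satisfies
$|m'-\rho't'|\le C$ for some $\rho'=\rho_{c'}$. If $\rho\ne\rho'$, then
$m\ne m'$ because $I_{\rho}$ and $I_{\rho'}$ are disjoint. If
$\rho=\rho'$, then $m\ne m'$ because $|\rho|(t'-t)>2C$. So $V_{t}$ and
$V_{t'}$ are supported in disjoint sets of degrees.

On the other hand, \eqref{eq:crossing} and \S\ref{sec:div}, applied to
all crossings between $t$ and $t'$, give:
\[
  \tr_{q}V_{t}\equiv\tr_{q}V_{t'}\mod r.
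\]
Therefore $\tr_{q}V_{t}\equiv0$ modulo $r$. This contradicts
\eqref{eq:lef} and proves Theorem \ref{thm:fixed}.\hfill$\square$

\subsection{Proof of Theorem \ref{thm:main}}

We may assume that $\alpha$ is positive, since changing its sign reverses
the flow and replaces $\gamma$ by $\gamma^{-1}$. Then $\alpha$ lifts to
the standard Liouville form on a $\Gamma$-invariant star-shaped
hypersurface $\Sigma$. The simple closed Reeb orbits in $Y$ are the
$\Gamma$-orbits of closed characteristics. If a closed characteristic is
$\gamma$-invariant, then its image has an iterate in the class of
$\gamma$. When $\gamma\ne1$, this image is non-contractible.

We need two classical facts about finite groups.
\begin{itemize}
\item In a group acting freely and linearly on a sphere, every subgroup
  whose order is a product of two primes, equal or not, is cyclic
  \cite[Theorem~5.3.1]{Wolf}.
\item A non-cyclic finite group whose proper subgroups are all cyclic is
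  $(\Z/r\Z)^{2}$, the quaternion group $Q_{8}$, or:
  \begin{equation}\label{eq:meta}
    \langle a,b\mid a^{\ell}=b^{r^{m}}=1,\ bab^{-1}=a^{e}\rangle,
  \end{equation}
  where $\ell\ne r$ are primes and $e$ has order $r$ modulo $\ell$
  \cite{MM}.
\end{itemize}
So a minimal non-cyclic subgroup $\Gamma_{1}$ of $\Gamma$ is either
$Q_{8}$, or of the form \eqref{eq:meta} with $m\ge2$.

To prove \ref{main-1}, choose $\Gamma_{1}$ inside the centralizer of
$\gamma$, so that \ref{H2} holds for $\Gamma_{1}$. If
$\Gamma_{1}=Q_{8}$, then \ref{H1} holds with $L=1$ and $r=2$. Otherwise
take $L=\langle a\rangle$. We must check that $\ell$ does not divide the
order of $\gamma$. If it did, a power of $\gamma$ of order $\ell$ would
commute with $a$, and would generate $L$ by the first fact above. Then
$b$ would commute with $a$, which is false.

The stabilizer in $\Gamma$ of a closed characteristic acts freely on it
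by time translations, and hence is cyclic. Thus no closed characteristic
is $\Gamma_{1}$-invariant. By Theorem \ref{thm:fixed}, infinitely many
are $\gamma$-invariant. This proves \ref{main-1}.

For \ref{main-2}, take any minimal non-cyclic subgroup $\Gamma_{1}$. It
has a central element $\gamma\ne1$, namely the involution of $Q_{8}$, or
$b^{r}$ in \eqref{eq:meta}. Apply \ref{main-1} to $\gamma$.

Finally, if $\Gamma$ is cyclic, then it is diagonal in some unitary
basis. It preserves every ellipsoid $\sum|z_{j}|^{2}/a_{j}=1$, and when
the $a_{j}$ are rationally independent the quotient has exactly $n$ simple
closed Reeb orbits.\hfill$\square$

\begin{remark}
  The proof gives no rate of growth for the number of orbits. It also
  does not decide whether every non-abelian finite group of unitary
  symmetries forces infinitely many closed characteristics, since
  Theorem \ref{thm:fixed} yields no contradiction when the relevant
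  subgroups have invariant complex lines.
\end{remark}

\end{document}
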